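\documentclass[11pt,twoside]{amsart}

\usepackage{amsmath,amssymb}
\usepackage{enumerate}
\usepackage{url}
\numberwithin{equation}{section}

\newcommand{\mi}{\mathrm{i}}
\newcommand{\ka}{\varkappa}
\newcommand{\eps}{\varepsilon}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calQ}{\mathcal{Q}}
\newcommand{\calS}{\mathcal{S}}
\DeclareMathOperator{\RE}{Re}
\DeclareMathOperator{\IM}{Im}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Res}{Res}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\title[Constant mean curvature tori are dense]{Constant mean curvature tori in $\R^3$ are dense\\ in the space of continuous maps}
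\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every continuous map from a torus to $\R^3$ is a uniform limit of immersions with constant mean curvature. In particular every closed curve is a limit of constant mean curvature tori, as conjectured by Pinkall. The approximating tori exist for all large values of the mean curvature and in every regular homotopy class, and a compact family of maps can be approximated within a single isospectral family. The proof applies Whitham deformations to spectral curves whose branch points lie on widely separated scales.
\end{abstract}

\maketitle

\section{Introduction and Definitions}

\subsection{Introduction}
By theorems of Hopf and Alexandrov, a closed surface of constant mean curvature (cmc) in $\R^3$ is a round sphere if it has genus zero or is embedded. Immersed cmc tori do exist. The first ones were found by Wente \cite{Wen} and made explicit by Abresch \cite{Ab}. Within a few years Pinkall and Sterling \cite{PS}, Hitchin \cite{Hit} and Bobenko \cite{Bob} had shown that every cmc torus is encoded by a hyperelliptic spectral curve together with a line bundle. The curve is subject to transcendental closing conditions. By work of Ercolani, Kn\"orrer and Trubowitz \cite{EKT} and of Jaggy \cite{Jag}, these have solutions in every genus $g\ge2$. Carberry and Schmidt \cite{CS} studied the closure of the set of solutions, and Carberry, Kilian, Klein and Schmidt \cite{CKKS} determined it completely for $g=2$. These results describe spectral data. They leave open which shapes the surfaces can have.

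Pinkall conjectured that there are enough cmc tori to approximate any closed curve in $\R^3$, which is then called their \emph{soul}. A proof was the stated goal of the project \cite{DFG}, in the course of which the blowups of \cite{CKKS,CKS} from the sinh--Gordon equation to other integrable systems were developed. On the side of the curves, Grinevich \cite{Gri} and Klein and Kilian \cite{KK} showed that the closed finite gap curves of the nonlinear Schr\"odinger (NLS) hierarchy are dense among all closed curves. Experiments of Schmitt \cite{Sch} show cmc surfaces bending around a circular soul. To our knowledge the conjecture has remained open.

We prove it here as a special case of a statement about surfaces: \emph{every continuous map from a torus to $\R^3$ is a uniform limit of cmc immersions}, see Theorem~\ref{Th:main}. So although the cmc equation is elliptic and completely integrable, its closed solutions of genus one obey a $C^0$--dense $h$--principle as soon as the mean curvature is allowed to be large. The flexibility does not come from collapsing necks, since the principal curvatures of our tori are bounded by a multiple of the mean curvature.

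\subsection{The definition of $\calC^g$}
We use a spectral parameter $\ka$ for which the real structure is complex conjugation and the Sym point is $\ka=\infty$. A \emph{configuration} is a finite sequence of points in the upper half plane with pairwise different real parts. Let $\calC^g$ be the set of configurations $\alpha=(\alpha_0,\dots,\alpha_g)$. The \emph{cuts} of $\alpha$ are the disjoint vertical segments $C_j=[\bar\alpha_j,\alpha_j]$. We put
\[
a_j=(\ka-\alpha_j)(\ka-\bar\alpha_j),\qquad \nu_j=\sqrt{a_j},\qquad \mu_j=\tfrac14\ln\frac{\ka-\alpha_j}{\ka-\bar\alpha_j},\qquad \nu=\nu_0\cdots\nu_g .
\]
The branches are holomorphic on $\C\setminus C_j$, with $\nu_j/\ka\to1$ and $\mu_j\to0$ at infinity. The \emph{spectral curve} $\Sigma_\alpha$ is the compact curve $\nu^2=a_0\cdots a_g$ of genus $g$. In the parameter $\lambda=(\ka-\alpha_0)/(\ka-\bar\alpha_0)$ it becomes a spectral curve in the sense of \cite{CS,CKKS}, with Sym point $\lambda=1$.

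\subsection{Differentials and the space $\calS^g$}
Let $\calQ_\alpha$ be the real vector space of holomorphic functions $q$ on $\PP^1\setminus\bigcup_jC_j$ with $q(\infty)=0$ and $\overline{q(\bar\ka)}=q(\ka)$ which near each cut have the form
\begin{equation}\label{eq:local q}
q=\theta_j+\nu_jh_j .
\end{equation}
Here $\theta_j$ is a real constant and $h_j$ is holomorphic in a neighbourhood of $C_j$, except that $h_0$ may have simple poles at $\alpha_0$ and $\bar\alpha_0$. The sum of the two boundary values of $q$ on $C_j$ is $2\theta_j$, so $\theta_j$ and $h_j$ are determined by $q$. We write
\[
\theta(q)=(\theta_0,\dots,\theta_g),\qquad p(q)=\Res_{\alpha_0}h_0,\qquad r(q)=\lim_{\ka\to\infty}\ka\,q(\ka),
\]
and call the $\theta_j(q)$ the \emph{frequencies} of $q$. By Lemma~\ref{L:moments}, $p:\calQ_\alpha\to\C$ is an isomorphism. The forms $\mi\,dq$ are the differentials $\Theta(b)$ with imaginary periods in \cite{CKKS}. We define
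\[
\calS^g=\{\alpha\in\calC^g\mid r(q)=0\text{ for all }q\in\calQ_\alpha\}.
\]
For $\alpha\in\calS^g$ and $q\in\calQ_\alpha$ the function $b=a_0\,\nu\,q'$ extends holomorphically over all cuts by \eqref{eq:local q}. Since $q'=O(\ka^{-3})$, it is a polynomial of degree at most $g$. We call $\alpha\in\calS^g$ \emph{regular} if the polynomials $b_1,b_2$ of a basis of $\calQ_\alpha$ are coprime and one of them has degree $g$. This is the condition $\deg\gcd(\mathcal{B}_a)=1$ of \cite{CS,CKKS}.

\subsection{The Sym map}
Let $\sigma_1,\sigma_2,\sigma_3$ be the Pauli matrices. We identify $v\in\R^3$ with $-\frac{\mi}{2}\sum v_k\sigma_k\in\mathfrak{su}(2)$, so that the commutator is the cross product. Put $D(w)=\exp(-\frac{\mi}{2}w\sigma_3)$. Given a configuration $\alpha$ and real \emph{phases} $\theta=(\theta_j)$, let
\[
N_j=D(\theta_j)\,e^{\mu_j\sigma_1}D(-\theta_j).
\]
By Lemma~\ref{L:RH} there is a unique holomorphic $2\times2$ matrix function $M=M(\ka;\alpha,\theta)$ on $\PP^1\setminus\bigcup_jC_j$ such that
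\begin{equation}\label{eq:RH}
M(\infty)=I\quad\text{and}\quad MN_j^{-1}\text{ extends holomorphically over $C_j$ for all $j$.}
\end{equation}
We define the \emph{Sym map} $X$ and a matrix $P$ by
\[
M=I+\ka^{-1}X(\alpha,\theta)+O(\ka^{-2}),\qquad P(\alpha,\theta)=(MN_0^{-1})(\alpha_0).
\]
If there is only one cut, then $M=N_0$ and
\begin{equation}\label{eq:one cut}
X(\alpha_0,\theta_0)=\IM\alpha_0\cdot(\cos\theta_0,\sin\theta_0,0).
\end{equation}
For $\alpha\in\calS^g$, a basis $(q_1,q_2)$ of $\calQ_\alpha$ and any $\theta^0\in\R^{g+1}$, we show in Proposition~\ref{P:cmc} that
\begin{equation}\label{eq:f}
f(x_1,x_2)=X\bigl(\alpha,\;\theta^0+x_1\theta(q_1)+x_2\theta(q_2)\bigr)
\end{equation}
is a cmc immersion with spectral curve $\Sigma_\alpha$. It closes to a torus if all frequencies of $q_1$ and $q_2$ lie in $2\pi\Z$.

\subsection{The Main Result}
Let $T^2=\R^2/\Z^2$, and give $C^0(T^2,\R^3)$ the supremum norm.

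\begin{theorem}\label{Th:main}
Let $K\subset C^0(T^2,\R^3)$ be compact and let $\delta>0$. Then there are $g\in\N$ and $C,H_0>0$ with the following property. Fix any $H\ge H_0$, any regular homotopy class of immersions $T^2\to\R^3$ and any non--empty open subset $U$ of the upper half plane. Then this class contains real analytic immersions $f_\Phi$, $\Phi\in K$, with constant mean curvature $H$ such that:
\begin{enumerate}
\item[(i)] $|f_\Phi(x)-\Phi(x)|<\delta$ for all $x\in T^2$.
\item[(ii)] The principal curvatures of $f_\Phi$ are at most $CH$ in absolute value.
\item[(iii)] $f_\Phi$ depends continuously on $\Phi$ in the $C^\infty$--topology. All $f_\Phi$ have the same spectral curve, of genus $g$, and the same conformal coordinate $x_1+\tau x_2$, with $\tau\in U$.
\end{enumerate}
\end{theorem}

\begin{corollary}[Pinkall's conjecture]\label{C:soul}
Let $\gamma:\R/\Z\to\R^3$ be continuous and let $\delta>0$. For every sufficiently large $H$ there is an immersion $f:T^2\to\R^3$ with constant mean curvature $H$ and
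\[
|f(x_1,x_2)-\gamma(x_1)|<\delta\quad\text{for all }x_1,x_2 .
\]
A non--empty compact subset of $\R^3$ is a Hausdorff limit of cmc tori if and only if it is connected.
\end{corollary}

\begin{remark}
The conjecture is stated informally in \cite{DFG}. We read it as uniform approximation of parameterised surfaces, so that the tori go around $\gamma$ exactly once. The introduction of \cite{CKS} proposes to detect a soul through asymptotic lines, and we do not address that finer picture. Theorem~\ref{Th:main} also says something new about isospectral deformations. Taking for $K$ a line segment, we obtain for any two knots a path of cmc tori which starts in a thin tube around the first knot and ends in a thin tube around the second.
\end{remark}

\subsection{Outline of proof}
We use configurations $\alpha=(\eps\eta,\beta)$ which consist of a fixed part $\beta$ and a small cluster $\eps\eta$ at the origin. The cluster contains $\alpha_0$ and makes the mean curvature of order $1/\eps$, but it changes the Sym map only by $O(\eps)$. The visible shape of \eqref{eq:f} is therefore governed by $\beta$ and by the frequencies at the cuts of $\beta$. We first show that every shape can be approximated, provided that these frequencies may be prescribed in $2\pi\Z$.

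The difficulty is that the frequencies are dictated by the spectral curve, and that those of the cluster must lie in $2\pi\Z$ as well. We do not aim at the desired values directly. Instead we choose $\eta$ so that $\alpha$ is a regular element of $\calS^g$ and all frequencies at the cuts of $\beta$ \emph{vanish}. We call such curves resonant. At a regular curve the frequencies are local coordinates, and they can be multiplied by a large number. Hence an arbitrarily small Whitham deformation of a resonant curve realises any prescribed frequencies at the cuts of $\beta$ and closes the surface at the same time. We find resonant curves by the implicit function theorem, starting from the curve $w^2=s^{2n}+1$.

The description \eqref{eq:RH} is borrowed from the theory of finite gap solutions of NLS \cite{KS,BT}, see also \cite{DIZ}. Separating the branch points into scales is suggested by the blowups in \cite{CKKS}. The new ingredients are Proposition~\ref{P:shapes}, the resonant curves of Theorem~\ref{Th:resonant}, and their use in Corollary~\ref{C:closing}.

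\subsection{Summary of sections}
Section~\ref{Se:prelim} derives the properties of \eqref{eq:f} from \eqref{eq:RH}. Section~\ref{Se:whitham} treats the Whitham deformations. In Section~\ref{Se:small} we compute the effect of small cuts on the Sym map and use it to approximate arbitrary shapes. The resonant curves are constructed in Section~\ref{Se:resonant}. Section~\ref{Se:proof} puts these results together, and Section~\ref{Se:condense} adds a rate of convergence for a dense set of limits.

\section{Preliminary results}\label{Se:prelim}
Let $A_j$ be positively oriented smooth loops which bound disjoint discs around the cuts $C_j$.

\begin{lemma}\label{L:moments}
Let $\alpha\in\calC^g$.
\begin{enumerate}
\item[(i)] For $\theta\in\R^{g+1}$ and $c\in\C$ define the real numbers
\begin{equation}\label{eq:moments}
\Lambda_k=\sum_{j=0}^g\frac{\theta_j}{2\pi\mi}\oint_{A_j}\frac{\ka^k\,d\ka}{\nu}+c\,\alpha_0^k+\bar c\,\bar\alpha_0^k\qquad(k\ge0).
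\end{equation}
The function $q=\nu\sum_k\Lambda_k\ka^{-k-1}$ extends to $\C\setminus\bigcup_jC_j$ and has the form \eqref{eq:local q} with these $\theta_j$ and with $\Res_{\alpha_0}h_0=c\cdot(\nu/\nu_0)(\alpha_0)$. It belongs to $\calQ_\alpha$ if and only if $\Lambda_0=\dots=\Lambda_g=0$, and then $r(q)=\Lambda_{g+1}$.
\item[(ii)] The map $p:\calQ_\alpha\to\C$ is an isomorphism, and $q$, $\theta(q)$ and $r(q)$ depend real analytically on $(\alpha,p(q))$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) The $\Lambda_k$ are real because $\overline{\nu(\bar\ka)}=\nu(\ka)$. Summing the series gives
\[
\frac{q}{\nu}=\sum_j\frac{\theta_j}{2\pi\mi}\oint_{A_j}\frac{d\zeta}{\nu(\zeta)(\ka-\zeta)}+\frac{c}{\ka-\alpha_0}+\frac{\bar c}{\ka-\bar\alpha_0}.
\]
Shrinking the loops gives the extension. Moving $A_j$ outwards across $\ka$ shows that the $j$--th term is $\theta_j/\nu$ plus a function holomorphic near $C_j$. This proves \eqref{eq:local q}. The last statement follows from $\nu\sim\ka^{g+1}$.

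(ii) Let $q\in\calQ_\alpha$ with $p(q)=0$. By \eqref{eq:local q}, $\IM q$ extends to a harmonic function on $\Sigma_\alpha$ which is odd under the hyperelliptic involution. It is therefore zero, and so are $q$ and $\theta(q)$. Hence $p$ is injective. Moreover, for $c=0$ the linear system $\Lambda_0=\dots=\Lambda_g=0$ for $\theta$ has only the trivial solution. So it has a unique solution for every $c$, and this solution depends analytically on $(\alpha,c)$.
\end{proof}

We recall a standard fact. Let $A$ be a finite union of positively oriented smooth loops bounding disjoint discs, and let $V$ be an invertible holomorphic matrix function near $A$. Consider matrix functions $R$ which are holomorphic on $\PP^1\setminus A$, with $R(\infty)=I$ and boundary values $R_{\rm out}=R_{\rm in}V$ on $A$. They correspond to the solutions $u=R_{\rm in}\in L^2(A)$ of
\begin{equation}\label{eq:SIE}
u-\calK\bigl(u(V-I)\bigr)=I,\qquad\text{via}\qquad R=I+\frac1{2\pi\mi}\oint_A\frac{u(V-I)}{\ka-\zeta}\,d\zeta .
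\end{equation}
Here $\calK$ is the bounded operator which takes the inner boundary values of this Cauchy integral. The operator acting on $u$ in \eqref{eq:SIE} is Fredholm for every continuous invertible $V$, see \cite{CG}.

\begin{lemma}\label{L:RH}
Problem \eqref{eq:RH} has exactly one solution. It satisfies $\det M=1$ and $M(\bar\ka)^*=M(\ka)^{-1}$, so $X\in\mathfrak{su}(2)$ and $\det P=1$. The maps $M$, $MN_j^{-1}$, $X$ and $P$ depend real analytically on $(\alpha,\theta)$ and are $2\pi$--periodic in each phase. For $c>0$ and $e\in\R$,
\begin{equation}\label{eq:scaling}
M(c\ka+e;c\alpha+e,\theta)=M(\ka;\alpha,\theta),\qquad X(c\alpha+e,\theta)=c\,X(\alpha,\theta).
\end{equation}
\end{lemma}
\begin{proof}
Put $R=M$ outside the loops and $R=MN_j^{-1}$ inside $A_j$. Then \eqref{eq:RH} becomes \eqref{eq:SIE} with $V=N_j$ on $A_j$. Replacing $\mu_j$ by $t\mu_j$ with $0\le t\le1$ deforms $V$ to $I$, so the Fredholm index is zero.

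For injectivity we use the argument of \cite{Zh}. A row of an element of the kernel yields a holomorphic row vector $v$ on the complement of the cuts, such that $v(\infty)=0$ and $vN_j^{-1}$ extends over $C_j$. Since $\overline{\mu_j(\bar\ka)}=-\mu_j(\ka)$, we have $N_j(\ka)N_j(\bar\ka)^*=I$. Hence $v(\ka)v(\bar\ka)^*$ extends over all cuts. It vanishes at infinity, so it is zero. On the real axis it equals $|v|^2$, and thus $v=0$.

The operator is therefore invertible. This gives existence, uniqueness and, as the loops can be kept locally fixed, analytic dependence. The functions $\det M$ and $M(\ka)M(\bar\ka)^*$ extend over all cuts and are constant. Periodicity and \eqref{eq:scaling} follow from uniqueness.
\end{proof}

The next proposition is the Sym--Bobenko formula \cite{Bob} in our notation.

\begin{proposition}\label{P:cmc}
Let $\alpha\in\calS^g$, let $(q_1,q_2)$ be a basis of $\calQ_\alpha$ and let $\theta^0\in\R^{g+1}$. Then \eqref{eq:f} is an immersion which is conformal with respect to $z=x_1p(q_1)+x_2p(q_2)$. For one of its two unit normals it has constant mean curvature $H=1/(2\IM\alpha_0)$. With $\vartheta=\theta^0+x_1\theta(q_1)+x_2\theta(q_2)$ we have
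\begin{equation}\label{eq:fz}
f_z=\Ad\bigl(P(\alpha,\vartheta)D(\vartheta_0)\bigr)E,\qquad E=\tfrac12\IM\alpha_0\,(I-\sigma_1)\sigma_3 .
\end{equation}
\end{proposition}
\begin{proof}
By Lemma~\ref{L:moments}(ii), $z$ is a linear coordinate on $\R^2$. Put $q=x_1q_1+x_2q_2$ and $F=M(\ka;\alpha,\vartheta)D(q)$, and let $d$ be the exterior derivative in $x$. Near $C_j$ the matrix $G_j=MN_j^{-1}D(\vartheta_j)$ is holomorphic in $\ka$, and \eqref{eq:local q} gives $F=G_j\,e^{\mu_j\sigma_1}D(\nu_jh_j-\theta_j^0)$. Hence
\[
dF\,F^{-1}=dG_j\,G_j^{-1}-\tfrac{\mi}{2}\,dh_j\;G_jK_jG_j^{-1},\qquad K_j=\nu_j\,e^{2\mu_j\sigma_1}\sigma_3 .
\]
As $\nu_je^{2\mu_j}=\ka-\alpha_j$ and $\nu_je^{-2\mu_j}=\ka-\bar\alpha_j$, the matrix
\[
K_j=\tfrac12\bigl((\ka-\alpha_j)(I+\sigma_1)+(\ka-\bar\alpha_j)(I-\sigma_1)\bigr)\sigma_3
\]
is polynomial in $\ka$, and $-\frac{\mi}2K_0(\alpha_0)=E$. So $dF\,F^{-1}$ is rational in $\ka$ with simple poles at $\alpha_0$ and $\bar\alpha_0$ and no other poles. Its residue at $\alpha_0$ is $\Ad(G_0(\alpha_0))E\,dz$, and its residue at $\bar\alpha_0$ is a multiple of $d\bar z$. Since $r(q)=0$, we have $F=I+f/\ka+O(\ka^{-2})$. Therefore
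\[
dF\,F^{-1}=\frac{f_z\,dz}{\ka-\alpha_0}+\frac{f_{\bar z}\,d\bar z}{\ka-\bar\alpha_0},
\]
and \eqref{eq:fz} holds. The matrix $E$ is nilpotent and non--zero, so $f$ is a conformal immersion. The Maurer--Cartan equation for $dF\,F^{-1}$ reads $(\bar\alpha_0-\alpha_0)f_{z\bar z}=[f_z,f_{\bar z}]$. With $z=u+\mi v$ this is $\Delta f=(\IM\alpha_0)^{-1}f_v\times f_u$, which is the equation of constant mean curvature $1/(2\IM\alpha_0)$.
\end{proof}

The same computation shows that $\nu F\sigma_3F^{-1}$ is polynomial in $\ka$. It is a polynomial Killing field with determinant $-a_0\cdots a_g$, so $\Sigma_\alpha$ is indeed the spectral curve of $f$.

\begin{lemma}\label{L:closed}
Suppose in addition that $\theta(q_1),\theta(q_2)\in2\pi\Z^{g+1}$, so that $f$ is defined on $T^2$.
\begin{enumerate}
\item[(i)] The regular homotopy class of $f$ is determined by the parities of the two integers $\theta_0(q_\ell)/2\pi$. Every class corresponds to one of the four pairs of parities.
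\item[(ii)] If the operator norm of $P(\alpha,\theta)$ is at most $B$ for all $\theta$, then the principal curvatures of $f$ are at most $(1+B^8)H$ in absolute value.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) By the Smale--Hirsch theorem \cite{Hir}, regular homotopy classes correspond to homotopy classes of maps from $T^2$ to the space of pairs of independent vectors in $\R^3$. This space has the homotopy type of $\mathrm{SO}(3)$, so the classes correspond to the four homomorphisms $\Z^2\to\Z/2$. For a conformal immersion the relevant map is $f_z$, with values in the cone of non--zero nilpotent matrices. This cone is the quotient of the simply connected group $\mathrm{SL}(2,\C)$ by the stabiliser of $E$, whose two components contain $I$ and $-I$. Under $x_\ell\mapsto x_\ell+1$ the lift $P(\alpha,\vartheta)D(\vartheta_0)$ in \eqref{eq:fz} is multiplied by $(-1)^{\theta_0(q_\ell)/2\pi}$. This proves (i).

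(ii) We have $\|P^{-1}\|=\|P\|$, and $D(\vartheta_0)$ is unitary. So by \eqref{eq:fz} any two values of $|f_z|^2$ differ by a factor of at most $B^8$. The Hopf differential is a constant multiple of $dz^2$, so the principal curvatures $k_1,k_2$ make $|k_1-k_2|\,|f_z|^2$ constant. By the Gauss--Bonnet theorem there is a point with $k_1k_2=0$, and there $|k_1-k_2|=2H$. Hence $|k_1-k_2|\le2B^8H$ everywhere.
\end{proof}

\section{The local Whitham flow}\label{Se:whitham}
Whitham deformations \cite{GS} are controlled by the following lemma, which is a version of the argument in \cite[Sections~4 and~5]{CS} and \cite[Lemma~3.1]{CKKS}. Keep $\alpha_0$ fixed. For $p_1,p_2\in\C$ let $q_\ell\in\calQ_\alpha$ be the element with $p(q_\ell)=p_\ell$, and define
\[
\Pi(\alpha_1,\dots,\alpha_g,p_1,p_2)=\bigl(\theta(q_1),\theta(q_2),r(q_1),r(q_2)\bigr).
\]
This is a real analytic map between spaces of real dimension $2g+4$.

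\begin{lemma}\label{L:whitham}
If $\alpha\in\calS^g$ is regular and $p_1,p_2$ are linearly independent over $\R$, then $\Pi$ is a local diffeomorphism at this point.
\end{lemma}
\begin{proof}
Let a dot denote the derivative, at fixed $\ka$, along a vector in the kernel of $d\Pi$. Since $\dot\theta_j=0$, equation \eqref{eq:local q} gives for $q=q_\ell$
\[
\nu_j\,\dot q=\tfrac12\dot a_jh_j+a_j\dot h_j,\qquad \nu_j\,q'=\tfrac12a_j'h_j+a_jh_j' .
\]
The first expression is holomorphic near $C_j$. This includes $j=0$, because $\dot a_0=0$. Moreover $\dot q_\ell=O(\ka^{-2})$. So $c_\ell=\nu\,\dot q_\ell$ is a real polynomial of degree at most $g-1$. For $j\ge1$ we have $\dot a_j(\alpha_j)=-\dot\alpha_j\,a_j'(\alpha_j)$, and hence
\begin{equation}\label{eq:branch}
a_0(\alpha_j)\,c_\ell(\alpha_j)=-\dot\alpha_j\,b_\ell(\alpha_j).
\end{equation}
Therefore the real polynomial $c_1b_2-c_2b_1$ vanishes at the $2g$ points $\alpha_j,\bar\alpha_j$ with $j\ge1$. Its degree is at most $2g-1$, so it is zero. As $b_1$ and $b_2$ are coprime, $(c_1,c_2)$ is a polynomial multiple of $(b_1,b_2)$. One of the $b_\ell$ has degree $g$, which forces $c_1=c_2=0$. Now \eqref{eq:branch} gives $\dot\alpha_j=0$, and $\dot q_\ell=0$ gives $\dot p_\ell=0$.
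\end{proof}

\begin{corollary}\label{C:closing}
Let $\alpha\in\calS^g$ be regular, and let $n\ge0$ be such that $\theta_j(q)=0$ for all $q\in\calQ_\alpha$ and all $j>n$. Let $k^1,k^2\in\Z^{g-n}$, and let $U$ be a non--empty open subset of the upper half plane. Then every neighbourhood of $\alpha$ contains an $\tilde\alpha\in\calS^g$ with $\tilde\alpha_0=\alpha_0$ for which $\calQ_{\tilde\alpha}$ has a basis $(\tilde q_1,\tilde q_2)$ with
\[
\theta(\tilde q_\ell)=2\pi(v^\ell,k^\ell),\quad v^\ell\in\Z^{n+1},\qquad p(\tilde q_2)/p(\tilde q_1)\in U .
\]
The parities of $v_0^1$ and $v_0^2$ can be prescribed.
\end{corollary}
\begin{proof}
Take $p_1=1$ and $p_2\in U$, and let $q_1,q_2\in\calQ_\alpha$ be the corresponding functions. For $L\in\N$ choose integers $v_j^\ell$ with $|v_j^\ell-L\theta_j(q_\ell)/2\pi|\le1$ for $0\le j\le n$, and with the prescribed parities for $j=0$. The remaining frequencies of $q_\ell$ vanish, so $\frac{2\pi}{L}(v^\ell,k^\ell)\to\theta(q_\ell)$ as $L\to\infty$. By Lemma~\ref{L:whitham}, for large $L$ the point
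\[
\bigl(\tfrac{2\pi}{L}(v^1,k^1),\tfrac{2\pi}{L}(v^2,k^2),0,0\bigr)
\]
has a preimage under $\Pi$ which is as close as we like to $(\alpha_1,\dots,\alpha_g,p_1,p_2)$. It consists of a configuration $\tilde\alpha$ and a basis of $\calQ_{\tilde\alpha}$ on which $r$ vanishes. Multiply this basis by $L$.
\end{proof}

\section{Small cuts}\label{Se:small}

\begin{lemma}\label{L:small}
Let $\beta$ be a configuration, and let $e_1,\dots,e_l$ be distinct real numbers which do not lie on its cuts. Let the configurations $\eta^1,\dots,\eta^l$ vary in compact sets. For small $\eps>0$ put $\alpha=(e_1+\eps\eta^1,\dots,e_l+\eps\eta^l,\beta)$, and write its phases as $\theta=(\psi^1,\dots,\psi^l,\varphi)$. Then $P(\alpha,\theta)=O(1)$ and
\[
X(\alpha,\theta)=X(\beta,\varphi)+\eps\sum_{j=1}^l\Ad\bigl(M(e_j;\beta,\varphi)\bigr)X(\eta^j,\psi^j)+O(\eps^2).
\]
Both estimates are uniform in $\theta$ and in the $\eta^j$. The second may be differentiated any fixed number of times with respect to $\theta$.
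\end{lemma}
\begin{proof}
Choose disjoint closed discs centred at the $e_j$ which do not meet the cuts of $\beta$. Put $M^0=M(\,\cdot\,;\beta,\varphi)$ and $M^j(\ka)=M((\ka-e_j)/\eps;\eta^j,\psi^j)$. Define $R=M(M^0)^{-1}$ outside the discs and $R=M(M^j)^{-1}(M^0)^{-1}$ in the $j$--th disc. By \eqref{eq:RH} and \eqref{eq:scaling}, $R$ extends over all cuts. On the $j$--th circle its jump is
\[
V=M^0M^j(M^0)^{-1}=I+\frac{\eps}{\ka-e_j}\Ad(M^0)X(\eta^j,\psi^j)+O(\eps^2).
\]
By Lemma~\ref{L:RH} and compactness this holds uniformly, also after differentiation with respect to $\theta$. The Neumann series for \eqref{eq:SIE} gives $u=I+O(\eps)$ in $L^2$, in the same sense. The coefficient of $1/\ka$ in $R$ is therefore
\[
X(\alpha,\theta)-X(\beta,\varphi)=\frac1{2\pi\mi}\oint u(V-I)\,d\zeta=\frac1{2\pi\mi}\oint(V-I)\,d\zeta+O(\eps^2),
\]
and the residue theorem yields the expansion. By \eqref{eq:SIE} we also have $R=I+O(\eps)$ near $e_1$. So $P(\alpha,\theta)=R(\alpha_0)M^0(\alpha_0)P(\eta^1,\psi^1)$ is bounded.
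\end{proof}

By \eqref{eq:one cut}, each small cut adds a circular motion to the Sym map. One large cut is enough to tilt the planes of these circles, and then their superpositions are dense.

\begin{proposition}\label{P:shapes}
Let $K\subset C^0(T^2,\R^3)$ be compact and let $\delta>0$. There are an even number $m\ge2$, a configuration $\beta=(\beta_1,\dots,\beta_m)$ whose cuts do not contain $0$, vectors $k^1,k^2\in\Z^m$ and $X_0\in\R^3$, and a continuous map $\varphi:K\to\R^m$, such that
\begin{equation}\label{eq:Phi0}
\Phi_0(x)=X_0+X\bigl(\beta,\;\varphi(\Phi)+2\pi(x_1k^1+x_2k^2)\bigr)
\end{equation}
satisfies $\sup|\Phi_0-\Phi|<\delta$ for all $\Phi\in K$.
\end{proposition}
\begin{proof}
Consider the configuration with the single point $\mi$ and the phase $0$. For real $e\ne0$ we have $M(e;\mi,0)=\exp(-\frac{\mi}2\arctan(1/e)\,\sigma_1)$, which acts on $\R^3$ as the rotation about the first axis by the angle $\arctan(1/e)$. Define $\iota_e:\C\to\R^3$ by applying this rotation to $(\RE\zeta,\IM\zeta,0)$. The images of $\iota_1$ and $\iota_{-1}$ are different planes. So there are $\R$--linear maps $\pi_\pm:\R^3\to\C$ with $\iota_1\pi_++\iota_{-1}\pi_-=\mathrm{id}$.

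The Fej\'er means of $\pi_\pm\circ\Phi$ converge uniformly in $x$ and in $\Phi\in K$. Hence there are a finite set $Z\subset\Z^2$ and continuous functions $c_{\pm,k}:K\to\C$ such that each $\Phi\in K$ is within $\delta/3$ of
\[
\sum_{\pm}\sum_{k\in Z}\iota_{\pm1}\bigl(c_{\pm,k}(\Phi)\,e^{2\pi\mi\langle k,x\rangle}\bigr).
\]
Choose $\varrho>0$ such that $|c_{\pm,k}|\le2\varrho$ for all of them. Any $c$ with $|c|\le2\varrho$ is the sum of the four numbers $\varrho\,e^{\mi\psi}$ with
\[
\psi=\pm\arccos\frac{\RE c}{2\varrho}\qquad\text{and}\qquad\psi=\frac\pi2\pm\arccos\frac{\IM c}{2\varrho},
\]
and these angles depend continuously on $c$. So the double sum has the form
\begin{equation}\label{eq:circles}
\varrho\sum_{j}\iota_{e_j}\bigl(e^{\mi(\psi_j(\Phi)+2\pi\langle k_j,x\rangle)}\bigr)
\end{equation}
with $8|Z|$ terms, where $e_j=\pm1$, $k_j\in Z$ and the $\psi_j$ are continuous on $K$. We move the $e_j$ slightly so that they become distinct and \eqref{eq:circles} changes by less than $\delta/3$. We also add one term with $e_j=2$, $k_j=0$ and $\psi_j=0$. This changes \eqref{eq:circles} by a fixed vector.

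Let $\beta^\eps$ consist of the points $e_j+\mi\eps\varrho$ with the phases $\psi_j(\Phi)+2\pi\langle k_j,x\rangle$, and of the point $\mi$ with the phase $0$. It has $m=8|Z|+2$ points. By Lemma~\ref{L:small} and \eqref{eq:one cut}, $\eps^{-1}X(\beta^\eps,\cdot)$ equals $\eps^{-1}(1,0,0)$ plus \eqref{eq:circles} plus $O(\eps)$. Fix $\eps$ so that this error is less than $\delta/3$. By \eqref{eq:scaling}, any real translate $\beta$ of $\eps^{-1}\beta^\eps$ whose cuts avoid $0$ has the required property.
\end{proof}

\section{Resonant spectral curves}\label{Se:resonant}

\begin{theorem}\label{Th:resonant}
Let $m\ge2$ be even, and let $\beta=(\beta_1,\dots,\beta_m)$ be a configuration whose cuts do not contain $0$. Put $n=m+4$ and $g=n+m$. Then there are $t,\eps_0>0$ and a continuous map $\eta:[0,\eps_0]\to\calC^n$ with $\eta_0\equiv\mi t$, such that for $0<\eps\le\eps_0$ the configuration $\alpha=(\eps\eta(\eps),\beta)$ is a regular element of $\calS^g$ and
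\[
\theta_j(q)=0\qquad\text{for all }q\in\calQ_\alpha\text{ and all }j>n.
\]
\end{theorem}

The proof occupies this section. We first write the conditions as a rank condition on a matrix which remains analytic at $t=\eps=0$.

Membership of $\calS^g$, regularity and the frequencies do not change when a configuration is rescaled. We therefore use the blown up parameter $s=\ka/\eps$ and the configuration $(\eta,\beta/\eps)$. Let $\eta_0=\mi t$, so that $\nu_0=s\sqrt{1+t^2/s^2}$. For small real $\xi=(\xi_d)_{|d|<n}$ let $\eta_1,\dots,\eta_n$ be the roots in the upper half plane of
\[
s^{2n}+1+\sum_{|d|<n}\xi_d\,s^{n+d},
\]
and let $w=\nu_1\cdots\nu_n$ be the square root of this polynomial. At $\xi=0$ the roots are $e^{\mi\phi_j}$ with $\phi_j=(2j-1)\pi/2n$. Their real parts are distinct, and they are non--zero because $n$ is even. So we can fix loops $A_0,\dots,A_n$ in $|s|<2$ which serve for all small $\xi$ and $t$. Let $a_\beta(\ka)=\prod_j(\ka-\beta_j)(\ka-\bar\beta_j)$, let $\nu_\beta$ be its square root with the cuts of $\beta$, and put
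\[
W(s)=\frac{\nu_\beta(0)}{w(s)\,\nu_\beta(\eps s)} .
\]
For $t,\eps>0$ the function $W/\nu_0$ is a real constant multiple of $1/\nu$.

On $A_0$ the three functions
\[
\chi_0=\frac{s}{s^2+t^2},\qquad\chi_1=\frac1{s^2+t^2},\qquad\chi_2=\frac2{t^2}\Bigl(\frac1{\nu_0}-\chi_0\Bigr)
\]
are analytic in $t$, and at $t=0$ they equal $s^{-1}$, $s^{-2}$ and $s^{-3}$. For $y=(y_1,\dots,y_n,y_0',y_1',y_2')\in\R^{n+3}$ define
\begin{equation}\label{eq:Lambda y}
\Lambda_k(y)=\sum_{j=1}^n\frac{y_j}{2\pi\mi}\oint_{A_j}\frac{s^kW}{\nu_0}\,ds+\sum_{j=0}^2\frac{y_j'}{2\pi\mi}\oint_{A_0}s^kW\chi_j\,ds .
\end{equation}
These real numbers are analytic in $(\xi,t,\eps)$ near the origin. For $t,\eps>0$ the integrals with $\chi_0$ and $\chi_1$ are sums of residues at $\pm\mi t$. Hence \eqref{eq:Lambda y} is exactly \eqref{eq:moments} with $\theta_j=0$ for $j>n$, and $y$ is related to $(\theta_0,\dots,\theta_n,c)$ by a linear isomorphism. Note that $g+1=2n-3$, and consider
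\[
T(\xi,t,\eps):\R^{n+3}\to\R^{2n-2},\qquad y\mapsto\bigl(\Lambda_0(y),\dots,\Lambda_{2n-3}(y)\bigr).
\]
By Lemma~\ref{L:moments}(i), for $t,\eps>0$ the kernel of $T$ embeds into $\calQ_\alpha$. Its elements have $r=0$, and $\theta_j=0$ for $j>n$. Since $\calQ_\alpha$ is two--dimensional, we conclude:
\begin{equation}\label{eq:criterion}
\text{if }\dim\ker T=2,\text{ then }\alpha\in\calS^g\text{ and }\theta_j=0\text{ on }\calQ_\alpha\text{ for all }j>n .
\end{equation}

At the origin everything can be expressed by the numbers
\[
J_k=\int_0^1\frac{u^{k-1}\,du}{\sqrt{1-u^{2n}}}=\frac{\sqrt\pi}{2n}\,\frac{\Gamma(k/2n)}{\Gamma(k/2n+1/2)}\quad(k>0),\qquad\rho_j=\frac{J_{n+j}}{J_{n-j}}\quad(0\le j<n).
\]

\begin{lemma}\label{L:numbers}
We have $k\,J_kJ_{n+k}=\pi/2n$. The $\rho_j$ are positive and strictly decreasing, and $\rho_2<\rho_1^2$.
\end{lemma}
\begin{proof}
The identity follows from $\Gamma(x+1)=x\Gamma(x)$. The integral shows that $J_k$ is positive and strictly decreasing in $k$, so the same holds for $\rho_j$. Regard $k$ and $j$ as real variables. The function $(\ln\Gamma)'''$ is strictly increasing, so $\ln J_k$ has negative third derivative. Hence $\ln\rho_j$ is strictly concave on $[0,n)$. It vanishes at $j=0$, which gives $\ln\rho_2<2\ln\rho_1$.
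\end{proof}

\begin{lemma}\label{L:kernel}
There is a linear map $y\mapsto\hat y$ to real functions on $\Z$ with
\begin{equation}\label{eq:hat}
\hat y(2n-k)=\hat y(k),\qquad\hat y(k+2n)=-\hat y(k),\qquad\hat y(0)=0,
\end{equation}
such that $\Lambda_k(y)=J_k\,\hat y(k)$ at $(\xi,t,\eps)=0$ for all $k\ge3$. The kernel of $T_0=T(0,0,0)$ has a basis $y^1,y^2$ with $\hat y^\ell(k)=\delta_{k\ell}$ for $1\le k\le n$. The image of $T_0$ is the set of $(x_0,\dots,x_{2n-3})$ with
\begin{equation}\label{eq:image}
\rho_j\,x_{n-j}-x_{n+j}=0\qquad\text{for }1\le j\le n-3 .
\end{equation}
\end{lemma}
\begin{proof}
At the origin $\nu_0=s$ and $W=1/w$ with $w^2=s^{2n}+1$. The cut $C_j$ with $1\le j\le n$ is a chord of the unit disc. On its two sides $w$ equals $\pm\sqrt{1+s^{2n}}$, where the root is holomorphic in the open disc and equals $1$ at $0$. We shrink $A_j$ onto this chord and then deform the chord to two radii. For $k\ge1$ this gives
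\begin{equation}\label{eq:chord}
\frac1{2\pi\mi}\oint_{A_j}\frac{s^{k-1}ds}{w}=\frac{\epsilon_j}{\pi\mi}\,J_k\bigl(e^{\mi k\phi_j}-e^{-\mi k\phi_j}\bigr)=\frac{2\epsilon_j}{\pi}J_k\sin k\phi_j ,
\end{equation}
with signs $\epsilon_j$ which do not depend on $k$. Put $\hat y(k)=\frac2\pi\sum_j\epsilon_jy_j\sin k\phi_j$. Then \eqref{eq:hat} holds because $2n\phi_j$ is an odd multiple of $\pi$. The integrals over $A_0$ vanish for $k\ge3$, so $\Lambda_k(y)=J_k\hat y(k)$ for these $k$.

If $\hat y(1),\dots,\hat y(n)$ vanish, then $\hat y\equiv0$ by \eqref{eq:hat}. The numbers $e^{\pm\mi\phi_j}$ are distinct, so $y_1=\dots=y_n=0$ follows. Thus $\hat y(1),\dots,\hat y(n)$ can replace $y_1,\dots,y_n$ as coordinates. Finally, $(\Lambda_0,\Lambda_1,\Lambda_2)$ depends on $(y_0',y_1',y_2')$ through a triangular matrix with diagonal entries $W(0)\ne0$. The statements about kernel and image now follow from $\hat y(n+j)=\hat y(n-j)$.
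\end{proof}

So $T_0$ has rank $n+1$. The matrices of this rank form a submanifold, and its normal space at $T_0$ is $\operatorname{Hom}(\ker T_0,\operatorname{coker}T_0)$.

\begin{lemma}\label{L:transversal}
The map $\xi\mapsto T(\xi,0,0)$ is transversal to this submanifold at $\xi=0$.
\end{lemma}
\begin{proof}
Let $3\le k\le2n-3$. For $t=0$ the integrals over $A_0$ in $\Lambda_k$ vanish for all $\xi$. At $\xi=0$ we have $\partial w^{-1}/\partial\xi_d=-\frac12s^{n+d}w^{-3}$. Moreover, for every $l\ge1$ the form
\[
\Bigl((l-n)\frac{s^{l-1}}{w}+n\frac{s^{l-1}}{w^3}\Bigr)ds
\]
is the differential of $s^l/w$. Taking $l=n+k+d$ and using \eqref{eq:chord}, we obtain
\[
\frac{\partial\Lambda_k(y)}{\partial\xi_d}=\frac{k+d}{2n}\,J_{n+k+d}\;\hat y(n+k+d).
\]
Here $4\le n+k+d\le4n-4$. By \eqref{eq:hat}, in this range $\hat y^\ell$ equals $1$ at $2n-\ell$, equals $-1$ at $2n+\ell$, and vanishes otherwise. Lemma~\ref{L:numbers} gives
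\begin{equation}\label{eq:J identity}
(n\mp\ell)\,J_{2n\mp\ell}=\frac{\pi}{2nJ_{n\mp\ell}} .
\end{equation}
Hence the differential of $\Lambda_k(y^\ell)$ is the linear form
\[
\frac{\pi}{4n^2J_{n+\ell}}\bigl(\rho_\ell\,\xi_{n-k-\ell}-\xi_{n-k+\ell}\bigr).
\]
We represent the linear form $\xi_d$ by the monomial $\zeta^d$. Inserting these differentials into the left hand sides of \eqref{eq:image} yields, up to non--zero factors, the Laurent polynomials
\[
(\rho_j\zeta^j-\zeta^{-j})(\rho_\ell\zeta^{-\ell}-\zeta^\ell),\qquad1\le j\le n-3,\quad\ell=1,2 .
\]
Transversality means that they are linearly independent.

A non--trivial relation has the form $(\rho_1\zeta^{-1}-\zeta)U_1+(\rho_2\zeta^{-2}-\zeta^2)U_2=0$, where $U_1$ and $U_2$ are non--zero linear combinations of the $\rho_j\zeta^j-\zeta^{-j}$. Comparing degrees shows that the largest indices $j$ occurring in $U_1$ and $U_2$ are $d+1$ and $d$, for some $d\ge1$. Let $u_1,u_2\ne0$ be the corresponding coefficients. The highest and the lowest power of $\zeta$ give
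\[
\rho_{d+1}u_1+\rho_du_2=0,\qquad\rho_1u_1+\rho_2u_2=0 .
\]
So $\rho_{d+1}\rho_2=\rho_d\rho_1$. This is impossible, because $0<\rho_{d+1}<\rho_d$ and $0<\rho_2<\rho_1$.
\end{proof}

By the implicit function theorem there is an analytic function $\xi(t,\eps)$ near $(0,0)$, with $\xi(0,0)=0$, along which $T$ has a two--dimensional kernel. From now on $\xi=\xi(t,\eps)$, so that \eqref{eq:criterion} applies.

\begin{lemma}\label{L:regular}
For all sufficiently small $t,\eps>0$ the configuration $\alpha\in\calS^g$ is regular.
\end{lemma}
\begin{proof}
At the origin $\Lambda_{2n-k}(y^\ell)=\delta_{k\ell}J_{2n-\ell}$ for $k,\ell\in\{1,2\}$. We extend $y^1,y^2$ to a continuous basis of $\ker T$ with the same normalisation. Put $Y_\ell=\sum_k\Lambda_k(y^\ell)s^{-k-1}$. By \eqref{eq:Lambda y} the coefficients are $O(2^k)$, uniformly in $(t,\eps)$. So $Y_\ell$ is holomorphic for $|s|>2$, depends continuously on $(t,\eps)$, and satisfies
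\begin{equation}\label{eq:Y}
Y_\ell=J_{2n-\ell}\,s^{\ell-2n-1}\bigl(1+O(1/s)\bigr)\qquad\text{uniformly for }|s|\ge3 .
\end{equation}
For $t,\eps>0$, a basis of $\calQ_\alpha$ is $q_\ell=\nu_0Y_\ell/W$. Up to a constant factor its polynomials are $b_\ell=(s^2+t^2)(\nu_0/W)\,q_\ell'$. Their degree is at most $g$, so their convergence can be tested on any circle. We compute their limits as $(t,\eps)\to(0,0)$ on two scales.

On the circle $|s|=3$ they converge to $s^3w\,(swY_\ell)'$, where now $w^2=s^{2n}+1$ and, by Lemma~\ref{L:kernel},
\[
Y_\ell=J_{2n-\ell}\,s^{\ell-2n-1}-J_{2n+\ell}\,s^{-\ell-2n-1}+O(s^{\ell-4n-1}).
\]
The limit is therefore $-(n-\ell)J_{2n-\ell}\,s^{2+\ell}+(n+\ell)J_{2n+\ell}\,s^{2-\ell}+O(s^{2+\ell-2n})$ at infinity. It is a polynomial, so the error term is zero. By \eqref{eq:J identity} the limits of $b_1$ and $b_2$ are non--zero multiples of
\[
s(1-\rho_1s^2)\qquad\text{and}\qquad1-\rho_2s^4 .
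\]
These have no common root since $\rho_2\ne\rho_1^2$. Thus for small $t,\eps$ the polynomial $b_2$ has four roots with $\ka=O(\eps)$, and $b_1$ does not vanish at any of them.

Now consider a fixed large circle in the parameter $\ka=\eps s$. By \eqref{eq:Y}, up to constant factors and near this circle,
\[
q_\ell=\ka^{\ell-n}\nu_\beta\,(1+O(\eps)),\qquad(s^2+t^2)\,\nu_0/W=\ka^{n+3}\nu_\beta\,(1+O(\eps)).
\]
So suitable multiples of the $b_\ell$ converge, as polynomials in $\ka$, to
\[
\ka^{n+3}\nu_\beta\,(\ka^{\ell-n}\nu_\beta)'=\ka^{\ell+2}B_\ell,\qquad B_\ell=\tfrac12\ka\,a_\beta'-(n-\ell)\,a_\beta .
\]
The polynomial $B_2$ has degree $2m$, with leading coefficient $m-(n-2)=-2$, and $B_2(0)\ne0$. A common root of $B_1$ and $B_2$ would be a root of $B_2-B_1=a_\beta$ and of $\ka a_\beta'$. There is none, as the roots of $a_\beta$ are simple and non--zero. Thus $b_2$ has $2m$ further roots near those of $B_2$, and $b_1$ does not vanish at these either.

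We have found $2m+4=g$ roots of $b_2$. Hence $b_2$ has degree $g$ and is coprime to $b_1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Th:resonant}]
Fix $t>0$ and $\eps_0>0$ so small that $\xi(t,\eps)$ is defined for $0\le\eps\le\eps_0$ and Lemma~\ref{L:regular} applies for $0<\eps\le\eps_0$. Let $\eta(\eps)$ consist of $\mi t$ and the roots $\eta_1,\dots,\eta_n$ which belong to $\xi(t,\eps)$. The theorem follows from \eqref{eq:criterion} and Lemma~\ref{L:regular}.
\end{proof}

\section{The Proof of Theorem~\ref{Th:main}}\label{Se:proof}

\begin{proof}[Proof of Theorem~\ref{Th:main}]
Apply Proposition~\ref{P:shapes} with $\delta/2$ in place of $\delta$. It provides $\beta$, $k^1$, $k^2$, $X_0$ and $\varphi(\Phi)$, and with them the maps $\Phi_0$ in \eqref{eq:Phi0}. Theorem~\ref{Th:resonant} provides $g$, $t$ and the resonant configurations $\alpha(\eps)=(\eps\eta(\eps),\beta)$. The $\eta(\eps)$ lie in a compact subset of $\calC^n$. So we can use Lemma~\ref{L:small} with a single cluster at $e_1=0$. After decreasing $\eps_0$, there is a constant $B$ such that for $\alpha=\alpha(\eps)$ with $0<\eps\le\eps_0$ and for all phases $\theta=(\psi,\varphi)\in\R^{n+1}\times\R^m$,
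\begin{equation}\label{eq:estimates}
|X(\alpha,\theta)-X(\beta,\varphi)|<B\eps,\qquad\|P(\alpha,\theta)\|<B .
\end{equation}
Put $C=1+B^8$ and $H_0=\max\{1/(2t\eps_0),\,B/(t\delta)\}$.

Let $H\ge H_0$, a regular homotopy class and $U$ be given. Put $\eps=1/(2tH)$. Then $\eps\le\eps_0$, $B\eps\le\delta/2$ and $\IM\alpha_0(\eps)=1/(2H)$. The phases range over a compact torus, so \eqref{eq:estimates} remains true for all $\alpha$ in a neighbourhood of $\alpha(\eps)$. In this neighbourhood Corollary~\ref{C:closing} gives an $\tilde\alpha\in\calS^g$ with $\tilde\alpha_0=\alpha_0(\eps)$, and a basis $(\tilde q_1,\tilde q_2)$ of $\calQ_{\tilde\alpha}$ with frequencies $2\pi(v^\ell,k^\ell)$ and with $\tau=p(\tilde q_2)/p(\tilde q_1)\in U$. We choose the parities of $v^1_0$ and $v^2_0$ which by Lemma~\ref{L:closed}(i) belong to the given class. Define
\[
f_\Phi(x)=X_0+X\bigl(\tilde\alpha,\;(0,\varphi(\Phi))+2\pi x_1(v^1,k^1)+2\pi x_2(v^2,k^2)\bigr).
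\]
By Proposition~\ref{P:cmc} this is a real analytic immersion of $T^2$ with constant mean curvature $H$, conformal coordinate $x_1+\tau x_2$ and spectral curve $\Sigma_{\tilde\alpha}$. It depends on $\Phi$ only through the continuous function $\varphi(\Phi)$, which proves~(iii). Lemma~\ref{L:closed}(ii) and the second estimate in \eqref{eq:estimates} give~(ii). The first estimate gives
\begin{equation}\label{eq:rate}
|f_\Phi(x)-\Phi_0(x)|<B\eps=\frac{B}{2tH}\le\frac\delta2 ,
\end{equation}
and (i) follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:soul}]
The first statement is Theorem~\ref{Th:main} for the single map $\Phi(x)=\gamma(x_1)$. Let $Z\subset\R^3$ be compact and connected. Its open $\delta$--neighbourhood is path connected, so it contains a closed curve through the points of a finite $\delta$--dense subset of $Z$. A cmc torus as in the first statement has Hausdorff distance at most $2\delta$ from $Z$. Conversely, a Hausdorff limit of compact connected sets is connected.
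\end{proof}

\section{Condensation of cmc tori}\label{Se:condense}
A family of cmc surfaces with $H\to\infty$ is said to \emph{condense} to a set if the surfaces lie within distance $O(1/H)$ of it \cite{Bu}. Mazzeo and Pacard \cite{MP} constructed embedded cmc tubes which condense to non--degenerate closed geodesics of Riemannian manifolds. Conversely, they showed that the limit curve must be a geodesic if the surfaces are suitable normal graphs over tubes. They conjectured the same for partial foliations whose principal curvatures are $O(H)$. For immersed tori the two bounds alone impose no such restriction. This does not affect their conjecture, since cmc tori in $\R^3$ are never embedded.

\begin{theorem}\label{Th:condense}
Let $\Phi:T^2\to\R^3$ be smooth, let $l\in\N$ and let $\delta>0$. There are a real analytic map $\Phi_0$ with $\|\Phi_0-\Phi\|_{C^l}<\delta$ and a constant $C$ with the following property. For all sufficiently large $H$ there is an immersion $f:T^2\to\R^3$ with constant mean curvature $H$, with $|f-\Phi_0|\le C/H$, and with principal curvatures at most $CH$ in absolute value. If $\Phi$ does not depend on $x_2$, then neither does $\Phi_0$. In particular, every smooth knot is isotopic to a real analytic knot to which cmc tori condense.
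\end{theorem}
\begin{proof}
For $K=\{\Phi\}$ all three approximations in the proof of Proposition~\ref{P:shapes} can be made in the $C^l$--norm. This is clear for the Fej\'er means and for the displacement of the $e_j$, and for the last step it is part of Lemma~\ref{L:small}. If $\Phi$ does not depend on $x_2$, then only frequencies in $\Z\times\{0\}$ occur, so $k^2=0$. The map $\Phi_0$ in \eqref{eq:Phi0} does not depend on $H$. Now the bounds follow from \eqref{eq:rate} and Lemma~\ref{L:closed}(ii). For knots take $l=1$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ab}
U.~Abresch, \emph{Constant mean curvature tori in terms of elliptic functions}, J. Reine Angew. Math. \textbf{374} (1987), 169--192.

\bibitem{BT}
M.~Bertola and A.~Tovbis, \emph{Maximal amplitudes of finite-gap solutions for the focusing nonlinear Schr\"odinger equation}, Comm. Math. Phys. \textbf{354} (2017), 525--547.

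\bibitem{Bob}
A.~I. Bobenko, \emph{All constant mean curvature tori in $\R^3$, $S^3$, $H^3$ in terms of theta-functions}, Math. Ann. \textbf{290} (1991), 209--245.

\bibitem{Bu}
A.~Butscher, \emph{CMC surfaces in Riemannian manifolds condensing to a compact network of curves}, arXiv:0910.4442.

\bibitem{CKKS}
E.~Carberry, M.~Kilian, S.~Klein, and M.~U. Schmidt, \emph{The space of genus two spectral curves of constant mean curvature tori in $\R^3$}, arXiv:2110.00436.

\bibitem{CKS}
E.~Carberry, S.~Klein, and M.~U. Schmidt, \emph{Blowing up sequences of constant mean curvature tori in $\R^3$ to minimal surfaces}, arXiv:2110.01574.

\bibitem{CS}
E.~Carberry and M.~U. Schmidt, \emph{The prevalence of tori amongst constant mean curvature planes in $\R^3$}, J. Geom. Phys. \textbf{106} (2016), 352--366.

\bibitem{CG}
K.~Clancey and I.~Gohberg, \emph{Factorization of matrix functions and singular integral operators}, Birkh\"auser, Basel, 1981.

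\bibitem{DIZ}
P.~Deift, A.~Its, and X.~Zhou, \emph{A Riemann--Hilbert approach to asymptotic problems arising in the theory of random matrix models, and also in the theory of integrable statistical mechanics}, Ann. of Math. \textbf{146} (1997), 149--235.

\bibitem{EKT}
N.~Ercolani, H.~Kn\"orrer, and E.~Trubowitz, \emph{Hyperelliptic curves that generate constant mean curvature tori in $\R^3$}, Integrable systems (Luminy, 1991), Progr. Math., vol. 115, Birkh\"auser, 1993, pp.~81--114.

\bibitem{Gri}
P.~G. Grinevich, \emph{Approximation theorem for the self-focusing nonlinear Schr\"odinger equation and for the periodic curves in $\R^3$}, Phys. D \textbf{152--153} (2001), 20--27.

\bibitem{GS}
P.~G. Grinevich and M.~U. Schmidt, \emph{Period preserving nonisospectral flows and the moduli space of periodic solutions of soliton equations}, Phys. D \textbf{87} (1995), 73--98.

\bibitem{Hir}
M.~W. Hirsch, \emph{Immersions of manifolds}, Trans. Amer. Math. Soc. \textbf{93} (1959), 242--276.

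\bibitem{Hit}
N.~Hitchin, \emph{Harmonic maps from a 2-torus to the 3-sphere}, J. Differential Geom. \textbf{31} (1990), 627--710.

\bibitem{Jag}
C.~Jaggy, \emph{On the classification of constant mean curvature tori in $\R^3$}, Comment. Math. Helv. \textbf{69} (1994), 640--658.

\bibitem{KK}
S.~Klein and M.~Kilian, \emph{On closed finite gap curves in spaceforms I}, SIGMA \textbf{16} (2020), 011.

\bibitem{KS}
V.~Kotlyarov and D.~Shepelsky, \emph{Planar unimodular Baker--Akhiezer function for the nonlinear Schr\"odinger equation}, Ann. Math. Sci. Appl. \textbf{2} (2017), 343--384.

\bibitem{MP}
R.~Mazzeo and F.~Pacard, \emph{Foliations by constant mean curvature tubes}, Comm. Anal. Geom. \textbf{13} (2005), 633--670.

\bibitem{PS}
U.~Pinkall and I.~Sterling, \emph{On the classification of constant mean curvature tori}, Ann. of Math. \textbf{130} (1989), 407--451.

\bibitem{DFG}
M.~U. Schmidt, \emph{The soul curve of cmc tori}, DFG project 414903103 (2018--2021), project description and final report abstract, \url{https://gepris.dfg.de/gepris/projekt/414903103}.

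\bibitem{Sch}
N.~Schmitt, \emph{Flowing CMC cylinders to tori}, \url{https://math.uni-tuebingen.de/user/nick/gallery/TorusFlowGenusTwo.html}.

\bibitem{Wen}
H.~C. Wente, \emph{Counterexample to a conjecture of H. Hopf}, Pacific J. Math. \textbf{121} (1986), 193--243.

\bibitem{Zh}
X.~Zhou, \emph{The Riemann--Hilbert problem and inverse scattering}, SIAM J. Math. Anal. \textbf{20} (1989), 966--986.

\end{thebibliography}
\end{document}
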